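# FINITE TYPE INVARIANTS AND THE VOLUME OF HYPERBOLIC LINKS

Claude

*Autonomous unpublished manuscript*

## Introduction

Two questions have accompanied finite type invariants from the beginning ([V], [B-L]): whether they separate knots, and what they know about the complement of a knot. For plat-closures of pure braids, Kalfagianni and Lin [K-L] tied their vanishing to the lower central series of the link group. For knots that series carries no information, and one turns to the geometry of the complement.

The volume conjectures ([K], [M-M], [C-Y]) predict that the hyperbolic volume is the growth rate of quantum invariants as the parameter tends to $1$. Zagier [Z] predicts similar growth near every root of unity. These conjectures have been verified for special families; see [D-K-Y], [B-D-K-Y]. For arbitrary link complements, Detcherry and Kalfagianni [D-K] bounded the growth by a large universal multiple of the volume.

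Here we show that finite type invariants determine the volume exactly, and that they classify hyperbolic knots up to finite ambiguity.

**Theorem 1.** *Hyperbolic links in $S^3$ with the same finite type invariants have the same volume. Only finitely many hyperbolic knots can have the same finite type invariants. For both statements the colored Jones polynomials suffice.*

The theorem follows from a formula for the volume. By a *cusped manifold* we mean a connected, oriented, non-compact hyperbolic 3-manifold of finite volume. Let $\tau=r/s$, where $r\ge3$ is odd, $s>0$ is even and $\gcd(r,s)=1$. Write $Z(M;\tau)$ for the $SO(3)$ Turaev–Viro invariant at $q=e^{\pi i/\tau}$, and set $\delta_N=3/(6N+2)$.

**Theorem 2.** *Let $M$ be a cusped manifold. For every sufficiently large $l_0$,*
$$\operatorname{Vol}(M)=\lim_{N\to\infty}\ \pi\delta_N\,\log\max_{1\le l\le l_0}|Z(M;2l+\delta_N)|.$$

This is a volume formula in the spirit of Zagier's conjecture, with a maximum over finitely many limiting roots of unity. We do not prove the original volume conjectures, nor that finite type invariants separate knots.

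For the lower bound we write $Z(M;\tau)$ as a finite combination of state integrals, with coefficients periodic in $\tau$. The integrals are exponentially small as $\tau\to0$, while $Z(M;\delta_N)=1$. Periodicity then forces some $Z(M;2l+\delta_N)$ to be exponentially large. This part builds on the use of angle structures by Andersen and Kashaev [A-K], the evaluation of state integrals at rational points in [G-K], and the modularity picture of [G-Z]. The decay of closely related integrals was proved in [L-M-S-W-Y].

For the upper bound we use that a trace is controlled by the powers of a matrix, so the growth rate can be estimated in infinite cyclic covers. We show that iterating such covers approximates any finite cover. This argument is modelled on Howie's towers [H] and on Agol's fibering criterion ([A], [F-K]). A form of Thurston's smearing ([Th]; compare [F-L-P-S]) then reduces the estimate to manifolds built from the figure-eight knot, where we use the quantum trace of Bonahon and Wong.

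In §1 we recall the state sums. In §2 we prove the lower bound. Cyclic covers are studied in §3 and applied to the upper bound in §4. In §5 we deduce the theorems.

## 1. Finite type invariants and state sums

Put $\{k\}=2\sin(\pi k/\tau)$ and $[k]=\{k\}/\{1\}$. A *coloring* of an ideal triangulation assigns integers $j_e\ge0$ to the edges. On each face they must satisfy the triangle inequalities and have sum at most $r-2$.

Give an edge the weight $[2j_e+1]$. Give a tetrahedron the Kauffman bracket of the tetrahedral network with colors $2j_e$, and a face the inverse of the bracket of the theta network. Then $Z(M;\tau)$ is the sum, over all colorings, of the product of the weights. It is denoted $TV'_r$ in [D-K-Y]. For $r=3$ there is only the zero coloring, so $Z(M;\delta_N)=1$.

**Proposition 1.1.** *The finite type invariants of a link $L$ determine its colored Jones polynomials $J_{L,\mathbf i}$, and these determine $Z(S^3\setminus L;\tau)$.*

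*Proof.* The Taylor coefficients of $J_{L,\mathbf i}(e^x)$ are of finite type [B-L]. By [D-K-Y],
$$Z(S^3\setminus L;\tau)=\frac{\{1\}^2}{r}\sum_{1\le\mathbf i\le (r-1)/2}|J_{L,\mathbf i}(q^2)|^2.\qquad\square$$

Throughout, $\Lambda(x)=-\int_0^x\log|2\sin y|\,dy$, and $v_3=2\max\Lambda$ is the volume of the regular ideal tetrahedron.

## 2. The lower bound

### 2a. A hypergeometric form of the state sum

Subdivide the Epstein–Penner decomposition of $M$ and insert flat tetrahedra (see [H-R-S]). We obtain an ideal triangulation with $\nu$ tetrahedra. Its dihedral angles are non-negative and sum to $2\pi$ around each edge, and its total volume is $\operatorname{Vol}(M)$.

In a tetrahedron, let $T_1,\dots,T_4$ and $Q_1,Q_2,Q_3$ be the sums of the $j_e$ over the faces and over the quadrilaterals. Its weight is a sum over integers $z$ with $\max T_a\le z\le\min(Q_1,Q_2,Q_3,r-2)$. A coloring together with such a $z$ for each tetrahedron is a *state* $u\in\mathbb Z^m$, where $m=2\nu$.

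Consider the following $n=16\nu$ affine functions of $u$:

- for each tetrahedron, the eight functions $z-T_a$, $\;Q_b-z$, $\;-2-z$;
- for each face with sum $T$, the function $T+1$ and the three functions $2j_e-T-1$.

Write them as $k_i=\ell_i(u)-a_i^0$ with $\ell_i$ linear. Their sum over one tetrahedron, or over one face, is $-2$. Let $\bar k_i\in[0,r-1]$ be the residue of $k_i$ modulo $r$. On states, $\bar k_i-k_i$ is $0$ or $r$, depending only on $i$.

We have $\{k\}!\{r-1-k\}!=(-1)^k\{r-1\}!$ and $\{r-1\}!=\pm r$. Hence the explicit weights in [D-K-Y, §2.2] give
$$Z(M;\tau)=\pm r^{7\nu}\sum_{\text{states}}\ \prod_e\{2j_e+1\}\prod_i\frac{(-1)^{\bar k_i}}{\{\bar k_i\}!}.\tag{1}$$
For $b\in\mathbb C^n$ we set
$$W(b;\tau)=\sum_{\text{states}}\ \prod_i e^{2\pi i b_i(\bar k_i+a_i^0)/\tau}\,\frac{(-1)^{\bar k_i}}{\{\bar k_i\}!}.$$

**Lemma 2.1.** *In any tetrahedron containing $e$, the function $2j_e$ is a sum of four of the $k_i$. Reduction modulo $r$ identifies the states with those $u\in(\mathbb Z/r)^m$ for which:*

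*(i) the eight $\bar k_i$ of each tetrahedron sum to $r-2$;*

*(ii) for each $e$, the corresponding sum $c_e$ of four $\bar k_i$ is even.*

*Proof.* The first seven functions sum to $z$. Also $2j_e=T_a+T_{a'}-Q_b$, where the two faces contain $e$ and the quadrilateral does not. This gives the first claim.

These formulas also show that an integer 8-tuple with sum $r-2$ equals $(z-T_a,\,Q_b-z,\,r-2-z)$ for a unique integer $z$ and unique $j_e\in\frac12\mathbb Z$. Non-negativity of the eight entries is equivalent to the inequalities defining a state. Under (i), $c_e$ lies in $[0,r-2]$ and is congruent to $2j_e$, so it does not depend on the tetrahedron. Condition (ii) says that $c_e/2$ is an integer. $\square$

### 2b. State integrals

Let $S$ be the double sine function with periods $1$ and $\tau$ (see [K-K], and the appendix of [A-K] for its asymptotics). It is normalized by
$$S(x+1)=2\sin(\pi x/\tau)S(x),\qquad S(x+\tau)=2\sin(\pi x)S(x),$$
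and $S(x)\sim\sqrt\tau/(2\pi x)$ at $0$. For $\tau>0$ its poles lie in $(-\infty,0]$ and its zeros in $[1+\tau,\infty)$. It has modulus one on $\operatorname{Re}x=(1+\tau)/2$, and
$$\log|S(x)|=\frac\pi\tau\Big(\operatorname{Re}x-\frac{1+\tau}2\Big)|\operatorname{Im}x|+O(1+|\operatorname{Re}x|)\quad\text{for }|\operatorname{Im}x|\ge1.\tag{2}$$

For $p=(a,b)\in\mathbb C^{2n}$ put $t=\sum b_i\ell_i$, with components $t_k$, and define
$$F(u)=e^{2\pi i t(u)/\tau}\prod_iS(a_i-\ell_i(u)),\qquad \psi(p;\tau)=\int F(u)\,du.$$
Let $\mathcal T$ be the open triangle with vertices $(1,0)$ and $(0,\pm\frac12)$. Set
$$\mathcal N=\Big\{(\ell(w),c):w\in\mathbb R^m,\ \sum c_i\ell_i=0\Big\},\qquad \mathcal K=\mathcal T^n+\mathcal N\subset\mathbb R^{2n}.$$
By (2), the integral over a suitable plane $w+i\mathbb R^m$ converges absolutely in the *tube* $\operatorname{Re}p\in\frac{1+\tau}2\mathcal K$. With $\mathbf e_i$ the standard basis, we have
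$$\begin{aligned}\psi(a+\tau\mathbf e_i,b)&=-ie^{\pi ia_i}\psi(a,b-\tfrac\tau2\mathbf e_i)+ie^{-\pi ia_i}\psi(a,b+\tfrac\tau2\mathbf e_i),\\ \psi(a+\ell(w),b+c)&=e^{2\pi it(w)/\tau}\psi(a,b)\qquad\text{for }(\ell(w),c)\in\mathcal N.\end{aligned}\tag{3}$$
There are symmetric equations with shifts by $1$ instead of $\tau$.

**Lemma 2.2.** *Fix $\tau>0$. There are real $a^*,t^*$ such that $\psi$ continues holomorphically, satisfying (3), to the following connected set $\Omega$. We require that $\operatorname{Im}t$ is near $t^*$, and that either $\operatorname{Im}a$ is near $a^*$, or $|\operatorname{Im}a|<|a^*|+1$ and all $\operatorname{Re}a_i>0$.*

*Proof.* For $v\in\mathbb R^m$ put $y_i=\operatorname{Im}a_i-\ell_i(v)$ and $g=\sum|y_i|\ell_i+2\operatorname{Im}t$. We integrate over contours
$$u=iv+\eta(v)+K|v|\,\zeta(v).$$
Here $\eta,\zeta$ are bounded real vector fields with bounded derivatives, subject to:

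1. where $|y_i|\le1$, we have $\ell_i(\zeta)=0$, and $\operatorname{Re}a_i-\ell_i(\eta)$ has a positive lower bound;
2. $\zeta_k=0$ where $|v_k|\le1$;
3. $g(\zeta)\ge C_0|\zeta|$ everywhere, and $g(\zeta)\ge1$ outside a compact set.

By (2), the term $K|v|\zeta$ changes $\log|F|$ by
$$-\frac\pi\tau K|v|\big(g(\zeta)+O(|\zeta|)\big)+O(1).$$
For large $C_0$, a large $K$ therefore gives any desired rate of exponential decay. The conditions are convex, so by Stokes' theorem the integral does not depend on the choices. In the tube we may take $\eta$ constant and decrease $K$ to zero. It remains to construct $\eta$ and $\zeta$.

Choose $a^*$ large and generic. For $\operatorname{Im}a$ near $a^*$ and any $v$, the forms $\ell_i$ with $|y_i|\le2$ are then independent. A partition of unity gives $\eta$. If all $\operatorname{Re}a_i>0$, take $\eta=0$.

Given $v$, let $V$ be the common kernel of the $\ell_i$ with $|y_i|\le2$ and of the coordinates with $|v_k|\le2$. Then $v=v'+O(1)$ with $v'\in V$, and
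$$g|_V=Hv'+2\operatorname{Im}t|_V+O(1).$$
Here $H$ is one of finitely many symmetric forms, and the errors do not depend on $t$. If $H$ is non-degenerate, $g|_V$ is large when $v$ is large. If $H$ is degenerate, evaluation on a null vector shows that $g|_V$ is large, provided $t^*$ is large and generic. So near each large $v$ there is a unit vector in $V$ on which $g\ge C_0$. A partition of unity gives $\zeta$. $\square$

Let $\mathcal L=\mathbb Z^n\times(\frac12\mathbb Z)^n$. On $p+\tau\mathcal L$, equations (3) give $n$ three-term equations. They also give $n$ two-term equations, indexed by an integral basis of $\mathcal N$. Let $\Pi$ be the Minkowski sum of the $2n$ Newton polytopes. It is $\overline{\mathcal T}^n$ plus segments in $\mathcal N$. A *window* is the set of points of $\mathcal L$ in a translate of $\Pi$.

**Lemma 2.3.** *For every window and every $k\in\mathcal L$, equations (3) express $\psi(p+\tau k)$ as a linear combination of the $\psi(p+\tau k')$ with $k'$ in the window. The coefficients are rational in $e^{\pi ia_i},e^{2\pi it_k},e^{\pi i\tau}$, and their denominators do not vanish identically for any $\tau$.*

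*Proof.* We adapt the construction of Canny and Emiris [C-E]. Give generic real weights $A_i$ and $B_k$ to $e^{\pi ia_i}$ and $e^{2\pi it_k}$. The weights of the coefficients of the $h$-th equation define an affine function $\omega_h$ on its Newton polytope $\Delta_h$.

Call a linear form $\xi$ *exceptional* if no $\omega_h-\xi$ has a unique minimum on $\Delta_h$. Write $\xi=(\xi',\xi'')$. For an exceptional form, $\xi''$ lies in the image of $\ell$ and $\sum\xi_i'\ell_i=-B$. Moreover, for each $i$, either $A_i+\xi_i''=0$ or $\xi_i'=\pm(A_i+\xi''_i)$. These are finitely many square linear systems with generic right sides. So the exceptional forms are finite in number, say of norm less than $R$.

Let the window come from $x+\Pi$. On a large open ball of radius $\rho$ put $\beta(w)=R|w|/(1-|w|/\rho)$, and define
$$H(k)=\min\Big\{\beta(w_0)+\sum\omega_h(w_h)\ :\ k=x+w_0+\sum w_h,\ \ w_h\in\Delta_h\Big\}.$$
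This is finite on a finite set of lattice points, which contains any given point if $\rho$ is large.

If $k$ is such a point outside the window, a minimizer has $w_0\neq0$. Each $w_h$ minimizes $\omega_h-\xi$, where $\xi=\nabla\beta(w_0)$, and $|\xi|\ge R$. So some $w_h$ is a unique minimum, and hence a vertex. For every other vertex $w$ of $\Delta_h$,
$$H(k-w_h+w)<H(k)-\omega_h(w_h)+\omega_h(w),$$
because the decomposition with $w$ in place of $w_h$ is not optimal.

Assign to $k$ the $h$-th equation based at $k-w_h$. This gives a square system for the values outside the window. Replace each parameter by $\epsilon^{\text{weight}}$, and write the unknown at $k$ as $\epsilon^{-H(k)}$ times a new unknown. As $\epsilon\to0$ the system becomes diagonally dominant. Hence its determinant is not zero. $\square$

**Proposition 2.4.** *The function $\psi(p;\tau)$ extends meromorphically to a neighborhood of $\mathbb C^{2n}\times(0,\infty)$.*

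*Proof.* For real $\tau<1$ we have $\tau<(1+\tau)/2$. So for each $p$ there is a window with all $p+\tau k'$ in the tube. The expressions of Lemma 2.3 agree with $\psi$ on $\Omega$, where all real parts occur. Hence they agree with each other and continue $\psi$. For $\tau>1$ we use shifts by $1$.

For complex $\tau=\kappa^2$ near the positive axis, integrate over planes parallel to $i\kappa\mathbb R^m$. Put $P=\operatorname{Re}(p/\kappa)/\operatorname{Re}\kappa$. The tube becomes $P\in\frac12(1+|\tau|^{-1})\mathcal K$, and the integral is holomorphic there in $(p,\tau)$. Whether a window fits depends only on $P$ and $|\tau|$. So the resulting expressions agree on overlaps, since they do so for real $\tau$.

When $|\tau|=1$, a window still fits unless a point of $P+\mathcal L$ lies on a facet hyperplane of $\mathcal K$. These hyperplanes are rational. Thus $\psi$ is meromorphic off a set $E$ on which $|\tau|=1$ and $P$ lies in a locally finite union of hyperplanes.

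To extend across $E$ at $(p_0,1)$, choose a real direction $w$ transverse to these hyperplanes. Use coordinates
$$p=p_0+\lambda w+p',\qquad\log\tau=c+\lambda^2,$$
with $p'$ in a complement of $w$. Take $|\lambda|\le\rho$, $|c|<\rho^2/2$ and $|p'|<\rho^2$. On $E$ we have $\operatorname{Re}\lambda=O(\rho^2)$, and hence $(\operatorname{Im}\lambda)^2=\operatorname{Re}c+O(\rho^4)$. For small $\rho$, the set $E$ therefore misses both $|\lambda|=\rho$ and $\operatorname{Re}c<-\rho^2/4$. The Hartogs–Levi extension theorem finishes the proof. $\square$

### 2c. A residue formula

We call a function of $\tau=r/s$ *periodic* if it is unchanged by $\tau\mapsto\tau+2$. For example, $s$ is periodic.

**Proposition 2.5.** *There is a finite set of pairs $(k,\mu)$, independent of $\tau$, with $k\in\mathcal L$ and $\mu$ a multi-index, such that*
$$\tau^{n/2}W(b;\tau)=\sum_{k,\mu}f_{k,\mu}(b;\tau)\,(\partial_a^\mu\psi)\big((a^0,b)+\tau k;\tau\big)$$
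*as meromorphic functions of $b$. The $f_{k,\mu}$ are entire in $b$ and periodic in $\tau$.*

*Proof.* It suffices to treat $\operatorname{Im}t$ near $t^*$.

*Step 1: a sum over $(\mathbb Z/r)^m$.* Since $r=s\tau$, we have $S(x+r)=2\varsigma\sin(\pi sx)S(x)$ with a periodic sign $\varsigma$. Put $a_i=a_i^0+\epsilon_i$, where $\epsilon_i$ is the small solution of
$$2\varsigma\sin(\pi s\epsilon_i)=\epsilon^{K_i}e^{2\pi isb_i}.\tag{4}$$
Here $K_i=1$ for face functions and $K_i=4\nu+1$ for tetrahedral ones. The $\ell_i$ of each face and each tetrahedron sum to zero. It follows that $F$ is invariant under $r\mathbb Z^m$ on the set $\mathbb Z^m+2\tau\mathbb Z^m$.

For $u\in\mathbb Z^m$ write $k_i=\bar k_i-rd_i$. Then
$$F(u)=\prod_i\epsilon^{K_id_i}\,e^{2\pi ib_i(\bar k_i+a_i^0)/\tau}\,S(\epsilon_i)\,\frac{(-1)^{\bar k_i}}{\{\bar k_i\}!}\,(1+O(\epsilon)).$$
The sum of the $d_i$ is at least $1$ over a tetrahedron, and lies between $1$ and $3$ over a face. By the choice of the $K_i$, the terms of lowest order in $\epsilon$ are exactly those satisfying Lemma 2.1(i). For these terms every face sum is $3$.

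Changing the sign in (4) for four functions with sum $2j_e$ preserves the invariance of $F$. Up to an overall sign, it multiplies the lowest terms by $(-1)^{c_e}$. We impose Lemma 2.1(ii) by averaging over these sign changes. The lowest coefficient of $\sum_{u\bmod r}F(u)$ is then $\tau^{n/2}W(b;\tau)$ times a periodic factor which is entire and nowhere zero in $b$.

*Step 2: an algebraic identity.* For even $h$, let $F_h$ be $F$ with every $a_i$ replaced by $a_i+h\tau$. Fix a large even $h$. On $\mathbb Z^m$, the ratio $F_h/F$ is a periodic constant whose order in $\epsilon$ is bounded independently of $\tau$.

Introduce a second variable $y$, and put
$$X_k=e^{2\pi iu_k},\qquad Y_k=e^{2\pi iy_k},\qquad w_k=X_k/Y_k-1.$$
Let $1+D_k$ be the operator adding $2\tau$ to both $u_k$ and $y_k$. It commutes with all the $w_l$. Let $\mathbb A$ be the ring of Laurent polynomials in $e^{\pi i\tau},e^{\pi ia_i},Y_k$, with the elements $1-e^{2\pi i(a_i+g\tau-\ell_i(y))}$, $g\in\mathbb Z$, inverted. For even $g$ set
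$$\mathcal M_g=\frac{F_g(u)}{F_h(y)}\,\mathbb A[X^{\pm1}].$$
The factors involving $t$ cancel under the shifts. So $D_k\mathcal M_g\subset\mathcal M_{g-g_0}$, with $g_0$ independent of $g$ and $h$.

Tensor with two exterior algebras on $m$ generators. Let $d$ be exterior multiplication by $(D_k)$ in the first, and $\partial$ contraction with $(w_k)$ in the second. These operators commute and have square zero. Since $(w_k)$ is a regular sequence, $\partial$ is exact in positive degrees.

The element $\varphi_0=F_h(u)/F_h(y)$ equals $1$ on $u=y$, so $d\varphi_0$ lies in the image of $\partial$. Inductively we find $\varphi_j$ of bidegree $(j,j)$, with coefficients in $\mathcal M_{h-jg_0}$, such that $\partial\varphi_{j+1}=d\varphi_j$. This is done once, with $\tau$ a variable.

Let $\phi_j$ be the component of $\varphi_{m-j}$ in which both index sets are $\{j+1,\dots,m\}$. Then
$$\pm w_{j+1}\phi_j\equiv D_{j+1}\phi_{j+1}+\sum_{k>j+1}D_k(\cdots)\pmod{w_1,\dots,w_j}.\tag{5}$$

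*Step 3: residues.* Take a contour from Lemma 2.2 with $\eta=(c,\dots,c)$, where $0<c<\tau$ is irrational. If $h$ is large, independently of $\tau$, its translates by $[0,2\tau]^m$ meet no poles of the functions $F_g$ that occur.

Define $I_j(\phi)$ by three operations:

- sum over $y\in2\tau\mathbb Z^m/r\mathbb Z^m$;
- for $k\le j$, sum over $u_k\in(y_k+\mathbb Z)\cap(c,c+2\tau)$;
- integrate the remaining variables over the slice $v_1=\dots=v_j=0$ of the contour.

Then $I_j$ kills multiples of $w_1,\dots,w_j$. The sum over $y$ is invariant under the shifts. By Cauchy's theorem and condition 2 on the contour, $I_j(D_k\phi/w_{j+1})$ is therefore zero for $k>j+1$, and is $I_{j+1}(\phi)$ for $k=j+1$. Dividing (5) by $w_{j+1}$ and iterating gives $I_0(\varphi_m)=\pm I_m(\varphi_0)$.

In $I_m$, the difference $u-y$ runs once through $(\mathbb Z/r)^m$, and $F_h(u)/F_h(y)=F_h(u-y)/F_h(0)$. Therefore
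$$\sum_{u\bmod r}F_h(u)=\pm F_h(0)\,I_0(\varphi_m)=\sum_kf_k\,\psi\big((a,b)+\tau k\big).$$
Here $k$ runs over a fixed finite subset of $\mathcal L$, and the arguments of $\psi$ lie in $\Omega$, also for $\epsilon=0$.

Each $f_k$ is a sum over $y$ of $F_h(0)/F_h(y)$ times a fixed element of $\mathbb A$. Take $y=2\tau y'$ with $0\le y_k'<s/2$. Then the ratio is $e^{-4\pi it(y')}$ times products of $O(s)$ consecutive factors $(2\sin\pi(a_i+g\tau))^{\pm1}$. So $f_k$ is periodic. Only the factors with $s\mid g$ vanish at $\epsilon=0$, so the pole order of $f_k$ is bounded independently of $\tau$.

Expand $\psi$ in powers of the $\epsilon_i$ and compare the coefficient found in Step 1. This gives the formula. $\square$

### 2d. Angle structures

A point $(\alpha,\beta)$ of $\frac12\overline{\mathcal T}$ determines an ideal tetrahedron, possibly degenerate, with angles
$$2\pi\alpha,\qquad A_\pm=\tfrac\pi2-\pi\alpha\pm2\pi\beta.$$
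Let $\operatorname{vol}(\alpha,\beta)$ be its volume, the sum of $\Lambda$ over these angles.

We expand meromorphic germs at $p=0$ as iterated Laurent series, in $\mathbb C((b_1))\cdots((b_n))((a_1))\cdots((a_n))$.

**Lemma 2.6.** *Let $(\alpha_i,\beta_i)\in\frac12\overline{\mathcal T}$ have total volume $V$, and suppose that $a^0-\alpha$ lies in the image of $\ell$. For $k\in\mathcal L$, each Laurent coefficient of $\psi((a^0,\beta)+\tau k+p;\tau)$ is meromorphic in $\tau>0$. As $\tau\to0$ it is $O(\tau^{-C}e^{-V/2\pi\tau})$ for some $C$.*

*Proof.* The first claim follows from Proposition 2.4. For $\tau\le\alpha\le\frac12$ we have, uniformly in $y$,
$$\log|S(\alpha+iy)|=-\frac1\tau\int_\alpha^{(1+\tau)/2}\log|2\sin\pi(x+iy)|\,dx+O(\log\tau^{-1}).\tag{6}$$
Within distance $\tau$ of the line $\alpha=(1+\tau)/2$, this is Poisson's formula for a strip, since both boundary values are known. For smaller $\alpha$ we use the functional equation and compare a sum with the integral of a monotone function.

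The function
$$y\mapsto2\pi\beta y-\int_\alpha^{1/2}\log|2\sin\pi(x+iy)|\,dx$$
has derivative $2\pi\beta-\arctan(\cot\pi\alpha\,\tanh\pi y)$. So it is concave, and is maximal where $e^{2\pi y}=\sin A_+/\sin A_-$. Its maximum is $-\operatorname{vol}(\alpha,\beta)/2\pi$. Indeed, both sides equal $-\Lambda(\pi\alpha)/\pi$ at $\beta=0$, and both have $\beta$-derivative $2\pi y$. Thus (6) gives
$$|S(\alpha+iy)|\,e^{2\pi\beta y/\tau}\le\tau^{-C}e^{-\operatorname{vol}(\alpha,\beta)/2\pi\tau}\,e^{-\pi|y|/2}.$$

Choose a fixed window far in the direction from $(\alpha,\beta)$ to the center of $\frac12\mathcal T^n$. For small $\tau$, the points $(\alpha,\beta)+\tau k'$ then lie, modulo $\mathcal N$, inside $\frac12\mathcal T^n$ at distance at least $3\tau$ from its boundary. Their volumes are $V+O(\tau\log\tau^{-1})$.

The last inequality and Cauchy's estimates on polydiscs of radius $\tau$ now bound the Taylor coefficients of $\psi$ at the window points. The coefficients in Lemma 2.3 are meromorphic at $(p,\tau)=(0,0)$, so they cost only powers of $\tau$. $\square$

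**Lemma 2.7.** *For every choice of signs $\sigma_e=\pm1$ there is $(\alpha,\beta)$ as in Lemma 2.6 with $\sum\beta_i\ell_i=\sum\sigma_ej_e$ and $V=2\operatorname{Vol}(M)$.*

*Proof.* Let $\alpha_i=-k_i(u)$ at the real point $j_e=-\frac12$, $z=w-2$. The number $w\in[0,\frac12]$ is chosen separately for each tetrahedron. Face functions have $\alpha=\frac12$, and we give them $\beta=0$. In a tetrahedron, the four functions $z-T_a$ have $\alpha=\frac12-w$, and the other four have $\alpha=w$. Denote their $\beta$-values by $\beta^T$ and $\beta^Q$.

Let $\theta_1,\theta_2,\theta_3$ be the dihedral angles. It suffices to make the eight functions contribute $\sum\sigma_e\theta_ej_e/2\pi$ and have volume $2\sum\Lambda(\theta_i)$.

For the $i$-th pair of opposite edges $e,e'$, put $x_i=(\sigma_e+\sigma_{e'})\theta_i/2$ and $y_i=(\sigma_e-\sigma_{e'})\theta_i/2$. One of these is $\pm\theta_i$ and the other is zero. The solutions of the linear condition are
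$$2\pi\beta^Q=c+\tfrac12(\pm x_1\pm x_2\pm x_3),\qquad2\pi\beta^T=c+\tfrac12(\pm y_1\pm y_2\pm y_3).$$
Here $c$ is free, and in each formula the signs run over the four triples with a fixed product. The two groups are exchanged by $w\mapsto\frac12-w$, so there are two cases.

Suppose $y_1=y_2=x_3=0$. Take $c=0$ and $2\pi w=\theta_3$. Two of the eight tetrahedra then have angles $\theta_1,\theta_2,\theta_3$, and the others are degenerate.

Suppose all $y_i=0$. Up to a common sign, the values of $2\pi\beta^Q-c$ are $\pi/2$ and $\theta_i-\pi/2$. Take $2\pi w=\gamma$ and, up to the same sign, $c=-\gamma/2$. Here $\gamma$ is the Brocard angle, defined by $\cot\gamma=\sum\cot\theta_i$, with $\gamma=0$ in the flat case. Five tetrahedra are degenerate, and three have angles $\gamma,\ \theta_i-\gamma,\ \pi-\theta_i$. We have
$$\sin(\theta_i-\gamma)=\frac{\sin\gamma\,\sin^3\theta_i}{\sin\theta_1\sin\theta_2\sin\theta_3}.$$
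It follows that their total volume has the same differential as $2\sum\Lambda(\theta_i)$ on the simplex $\sum\theta_i=\pi$. Both functions vanish on its boundary, so they are equal. $\square$

### 2e. Shifting the parameter

**Proposition 2.8.** *There are $l_0$ and $C$ such that, for all large $N$,*
$$\max_{1\le l\le l_0}|Z(M;2l+\delta_N)|\ge N^{-C}e^{\operatorname{Vol}(M)/\pi\delta_N}.$$

*Proof.* Expand the sines $\{2j_e+1\}$ in (1). The term with signs $\sigma$ is $W(\beta;\tau)$, with $\beta$ from Lemma 2.7, times $e^{\pi i\sum\sigma_e/\tau}$ and a periodic factor.

Take the constant term of Proposition 2.5 at $b=\beta$. Only a fixed finite set of Laurent coefficients contributes, since a well-ordered support contains only finitely many exponents with all entries non-positive. We obtain
$$Z(M;\tau)=\pm r^{7\nu}\tau^{-n/2}\,f(\tau)\cdot\Psi(\tau).\tag{7}$$
Here $f$ is a periodic vector. The vector $\Psi$ is meromorphic along $(0,\infty)$ and is $O(\tau^{-C}e^{-\operatorname{Vol}(M)/\pi\tau})$ as $\tau\to0$.

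In (7) we exclude those $\tau$ at which the leading coefficient of a denominator vanishes. They are finite in number in each bounded interval, because the denominators in Lemma 2.3 are analytic at $\tau=0$.

Work over the field of meromorphic functions on $(0,\infty)$. The families $\{\Psi(\tau+2l)\}_{l\ge0}$ and $\{\Psi(\tau+2l)\}_{l\ge1}$ have the same rank, since their minors are translates of each other. So they have the same span. Cramer's rule gives
$$\Psi(\tau)=\sum_{l=1}^{l_0}c_l(\tau)\Psi(\tau+2l).$$
Each $c_l$ is linear in $\Psi(\tau)$, with coefficients meromorphic at $\tau=0$. Hence $c_l(\tau)=O(\tau^{-C'}e^{-\operatorname{Vol}(M)/\pi\tau})$.

Now multiply by $f(\tau)=f(\tau+2l)$ and set $\tau=\delta_N$. The result follows from (7) and $Z(M;\delta_N)=1$. $\square$

## 3. Infinite cyclic covers

### 3a. Good complexes

A *complex over $M$* is a finite CW complex with a map to the cusped manifold $M$. Maps between such complexes must commute with the maps to $M$ up to homotopy. For $\alpha\in H^1(A;\mathbb Z)$, let $A_\alpha$ be the associated $\mathbb Z$-cover, which may be disconnected.

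**Definition 3.1.** The *good* complexes form the smallest class such that:

(i) $A$ is good if $A\to M$ factors, up to homotopy, through a graph;

(ii) $A$ is good if, for some $\alpha$, all finite subcomplexes of $A_\alpha$ are good.

We may argue by induction over this definition. Pulling back classes shows that a complex which maps to a good complex is good. Extending classes by zero shows that goodness is preserved by adding 0-cells and 1-cells, and then that it is preserved by disjoint union.

**Theorem 3.2.** *Every complex over $M$ is good.*

### 3b. An attaching lemma

Call a pair $(G,R)$ over $M$ *attachable* if $A\cup_RG$ is good whenever $A$ is good and $R\to A$ is a map over $M$.

**Lemma 3.3.** *Let $G$ be connected, with $b_2(G,R)\le b_1(G,R)$. Let $R$ have components $R_1,\dots,R_k$, where $k\ge1$ and each $\pi_1R_i$ has non-trivial image in $\pi_1M$. Suppose that for every $\alpha\ne0$, the cover $G_\alpha$ is an increasing union of finite complexes $K$ with $(K,K\cap R_\alpha)$ attachable. Then $(G,R)$ is attachable.*

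*Proof.* *Step 1: configurations.* A *configuration* is a finite complex, its *base*, with finitely many copies of $G$ attached along $R$. A *morphism* maps base to base and copies to copies, respecting the attaching maps up to homotopy. Call a configuration $X$ *removable* if every configuration over $M$ which has a good base and a morphism to $X$ is good. Anything with a morphism to a removable configuration is removable. We use three rules.

(a) If a class on $X$ is non-zero on every copy, then $X$ is removable. Indeed, finite parts of the cover are obtained from finite parts of the cover of the base by attaching complexes $K$.

(b) If a class $\alpha$ is zero on every copy, and all finite subconfigurations of $X_\alpha$ are removable, then $X$ is removable.

(c) Divide the copies into two sets. Suppose that $X$ becomes removable when the first set is deleted, and also when the second set is counted as part of the base. Then $X$ is removable, by attaching the second set and then the first.

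If $H^1(G,R)\to H^1(G)$ is non-zero, rule (a) proves the lemma. Otherwise $b_1(G,R)=k-1$, and so
$$O=\operatorname{coker}\big(H^1(G;\mathbb Q)\to H^1(R;\mathbb Q)\big)$$
has dimension at most $k-1$.

*Step 2: grids of circles.* Suppose we are given complexes $A_1,\dots,A_k$ and finite families $L_i$ of maps $R_i\to A_i$. Their *grid* is the following configuration.

- For each $i$ and each element of $\prod_{i'\ne i}L_{i'}$, take a copy of $A_i$.
- Join all vertices of these copies to a new cone point by edges.
- For each $f=(f_1,\dots,f_k)\in\prod L_i$, attach a copy $G_f$. Its part $R_i$ is glued by $f_i$ to the copy of $A_i$ indexed by $(f_{i'})_{i'\ne i}$.

We claim that the grid is removable if all $A_i$ are circles and all the maps define non-zero classes. By (a), (c) and induction, it suffices to do the following. Given a non-empty set of the $G_f$, we must find a class on the base which extends over all of them and is non-zero on at least one.

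Let $o(f_i)\in O$ be the image of the class of $f_i$. Let $\rho\le k-1$ be the largest rank of $o(f_1),\dots,o(f_k)$ among the given copies, attained at $f^0$. Choose a set $I$ of $\rho+1$ indices such that the $o(f_i^0)$, $i\in I$, have rank $\rho$. Choose an alternating $\rho$-form $\omega$ on $O$ which is non-zero on their span.

On a circle of type $i\in I$, take the generator times
$$\pm\,\omega\big(o(f_{i'}):i'\in I\setminus\{i\}\big),$$
with alternating signs. Take zero on the other circles. This is well defined, because the coefficient does not involve $f_i$. The obstruction to extending over $G_f$ is the contraction of $\omega$ with $\bigwedge_{i\in I}o(f_i)$, which vanishes. The class is non-zero on $G_{f^0}$. Clearing denominators proves the claim.

*Step 3: general grids.* The *clear* pairs $(A_i,L_i)$ form the smallest class with the following two properties. A pair with $L_i=\emptyset$ is clear. A pair is also clear if, for some $\alpha$, every pair $(A',L')$ is clear, where $A'\subset(A_i)_\alpha$ is finite and $L'$ is a finite family of lifts to $A'$ of those maps in $L_i$ on which $\alpha$ vanishes. Clearness pulls back under maps.

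If $A_i$ is a graph and the maps are non-trivial on $\pi_1$, the pair is clear. To see this, choose for each map a cyclically reduced closed path representing a non-trivial element of its image. Choose $\alpha$ non-zero on all embedded circles. A closed lift of such a path has the same length and strictly more distinct edges. So after boundedly many steps no map lifts.

By induction over Definition 3.1, it follows that $(A_i,L_i)$ is clear whenever $A_i$ is good and the maps are over $M$.

We now show, by induction on $d$, that a grid is removable if its first $d$ pairs are clear and the others are as in Step 2. The case $d=0$ is Step 2. For the inductive step, use induction over the clearness of $(A_d,L_d)$. Let $\alpha$ be the class it provides. Split $L_d=L^*\sqcup L^0$, according as $\alpha$ is non-zero or zero on the map.

First count the copies with $f_d\in L^0$ as part of the base. Map each $A_d$ to a circle by $\alpha$. Send everything indexed by an element of $L^0$ to the cone point; this is possible because the maps in $L^0$ become null-homotopic. We obtain a morphism to the grid with $(S^1,L^*)$ in place $d$. That grid is removable by the case $d-1$.

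Next delete the copies with $f_d\in L^*$. The result maps to the grid with $(A_d,L^0)$ in place $d$. On this grid take the class given by $\alpha$ on each $A_d$ and by zero elsewhere, using one fixed null-homotopy for each map in $L^0$. Finite subconfigurations of its cover map to grids with some $(A',L')$ in place $d$. These are removable by induction. Rules (b) and (c) complete the step.

In particular, $G$ with $k$ disjoint good complexes attached along $R_1,\dots,R_k$ is good.

*Step 4: arbitrary attachments.* Consider $G$ with disjoint good complexes $A_1,\dots,A_j,B$, where $A_i$ is attached along $R_i$ and $B$ along $R_{j+1},\dots,R_k$. We show that the union is good by downward induction on $j$. The case $j=k-1$ is Step 3.

For $j<k-1$, take the class dual to a collar of $R_{j+1}$. Its cover is a chain of copies of $B$, joined by copies of $G\cup A_1\cup\dots\cup A_j$. Build a finite chain one link at a time. Each new $G$ meets a new $B$ along $R_{j+1}$, and the previous chain along $R_{j+2},\dots,R_k$. So all finite chains are good by the case $j+1$. The case $j=0$ is the lemma. $\square$

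### 3c. Sutured manifolds

We use three results of Gabai.

- Every non-zero class on a taut sutured manifold is dual to a groomed surface giving a taut decomposition [G2, Lemma 0.7].
- If the result of a decomposition is taut, then so was the original manifold, unless it was a solid torus without sutures [G2, Lemma 0.4].
- Connected taut sutured manifolds have a complexity with values in a well-ordered set. Under a taut decomposition along a connected surface, no resulting component has larger complexity. If the surface is homologically non-trivial, the complexity decreases ([G1, §4], as stated in [F-K, Theorem 3.5]).

*Proof of Theorem 3.2.* It suffices to treat a compact core of $M$. Choose $\phi\in H^1(M;\mathbb Z)$ non-zero on every cusp. Then $\ker\phi$ contains no $\mathbb Z^2$.

Call a connected taut sutured manifold in $M$ a *piece* if its fundamental group injects into $\ker\phi$. A piece contains no incompressible torus. So its sutures are annuli, and both $R_+$ and $R_-$ are non-empty. We show, by induction on complexity, that $(G,R_-)$ is attachable for every piece $G$.

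If $R_\pm$ has a disc component, then $G$ is a product ball and there is nothing to prove. Otherwise $\chi(G,R_-)=0$, so $b_2(G,R_-)=b_1(G,R_-)$. We verify the remaining hypothesis of Lemma 3.3.

Given $\alpha\ne0$, decompose $G$ into a taut $G'$ along a groomed surface $F$ dual to $\alpha$, without spheres. On each component of $R_\pm$, the closed curves of $\partial F$ are parallel, coherently oriented and non-separating. This has two consequences.

First, $F$ is incompressible. A compressing curve would bound a disc in $R_\pm(G')$, and an innermost curve of $\partial F$ in that disc would be inessential in $R_\pm(G)$.

Second, suppose that some components of $F$ cut off a region whose boundary is all of one sign. Then the region is bounded by closed components of $F$ and of $R_\pm$, so it is not a solid torus. We may therefore cut along the components of $F$ one at a time through taut manifolds, starting with a homologically non-trivial one. Hence the components of $G'$ are pieces of smaller complexity.

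Each component $F_0$ of $F$ is attachable along $F_0\cap R_-$:

- If part of its boundary is outside $R_-$, attaching it amounts to adding a graph.
- If it is closed, it is good, because compact subsurfaces of a non-trivial $\mathbb Z$-cover are homotopy equivalent to graphs.
- Otherwise its boundary curves are essential and $\chi(F_0)\le0$. Its non-trivial $\mathbb Z$-covers are exhausted by surfaces of the first kind, so Lemma 3.3 applies to $(F_0,\partial F_0)$.

Now $G_\alpha$ is exhausted by finite stacks $K$ of copies of $G'$. We obtain $K$ from $K\cap(R_-)_\alpha$ by attaching the bottom copy of $F$, and then each copy of $G'$ in turn along $R_-(G')$. So this pair is attachable, and Lemma 3.3 completes the induction.

Finally, cut $M$ along a taut surface dual to $\phi$. Finite stacks in $M_\phi$ are built from a surface by attaching pieces, so they are good. Hence $M$ is good. $\square$

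## 4. The upper bound

In this section $l\ge1$ is fixed and $\tau=2l+\delta_N$, so that $r=O(N)$. Constants may depend on $l$ but not on $N$.

### 4a. Patterns

Suppose that $|x|=1+O(1/r)$ and $k\le r$, and that all the factors below have modulus at least $c/r$. Then
$$\Big|\sum_{h=1}^k\log|1-xq^{2h}|\Big|\le\frac{v_3}{\pi\delta_N}+O(\log N).\tag{8}$$
Indeed, $q^{4l}=e^{-2\pi i\delta_N/\tau}$, so grouping $h$ modulo $2l$ gives $2l$ Riemann sums of step $\delta_N/\tau$. Up to $O(\log N)$, their total is $(\tau/\delta_N)\int\log|1-e^{4\pi il\theta}|\,d\theta$ over an interval. This integral has modulus at most $v_3/(2\pi l)$. In particular, all quantum factorials, their inverses and all weights are $e^{O(N)}$.

A *pattern* $P$ is a finite set of oriented tetrahedra, with some pairs of faces glued by orientation-reversing maps. Let $|P|$ be the number of tetrahedra and $|\partial P|$ the number of unglued faces. An edge is *interior* if the tetrahedra close up around it.

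Given colors $c$ on the other edges, let $Z(P,c)$ be the sum over colorings of the interior edges. It uses the weights of the tetrahedra, the glued faces and the interior edges. Set
$$\|P\|=\limsup_{N\to\infty}\ \pi\delta_N\log\max_c|Z(P,c)|.$$

Remove neighborhoods of the vertices of $P$ to obtain a manifold $Y$. By Turaev's shadow formula ([Tu, Chapter X]; see also [Ca]), $Z(P,c)$ is the Reshetikhin–Turaev invariant of the double of $Y$, containing the colored graph dual to the unglued faces. This holds up to a fixed power of $\{1\}/\sqrt r$, which does not affect $\|P\|$.

The *dual complex* of $P$ has a vertex for each tetrahedron, an edge for each glued pair of faces, and a 2-cell for each interior edge. An integral cocycle $\alpha$ on it defines a $\mathbb Z$-cover of $P$. Let $P[\alpha,d]$ be the pattern formed by $d$ consecutive sheets. Then $|\partial P[\alpha,d]|\le d|\partial P|+O(1)$.

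**Lemma 4.1.** *There is a constant $C$, independent of $P$, with the following properties.*

*(a) If $P'$ is obtained from $P$ by ungluing a face or deleting a tetrahedron, then $\|P\|\le\|P'\|+C$.*

*(b) If $P'$ subdivides $P$, and $b$ of its unglued faces are not faces of $P$, then $\|P\|$ and $\|P'\|$ differ by at most $Cb$.*

*(c) For fixed $P$ and $\alpha$, we have $\|P\|\le\|P[\alpha,d]\|/d+O(1/d)$.*

*Proof.* (a) The omitted weights are $e^{O(N)}$, and the new boundary edges have only polynomially many colorings.

(b) Interpolate between the two boundary triangulations by a collar of $O(b)$ tetrahedra. By the shadow formula, either pattern with the collar attached has the same growth as the other. Now use (a).

(c) Fix $c$. Form the transfer matrix $\mathsf T$ of one sheet, indexed by the colorings of the interior edges which cross from the negative to the non-negative sheets. Its size $D$ is polynomial in $N$, and $Z(P,c)=\operatorname{tr}\mathsf T$. Hence
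$$|Z(P,c)|\le D\,\big(D\max|(\mathsf T^d)_{xy}|\big)^{1/d}.$$
Up to boundedly many weights, the entries of $\mathsf T^d$ are state sums of $P[\alpha,d]$. $\square$

Let $B$ be a triangulated closed or cusped manifold; finite vertices are allowed. A pattern is *over $B$* if its tetrahedra and gluings are copies of those of $B$, and every chain of gluings going once around an edge of $B$ either closes up or is interrupted. Put $\deg P=|P|/|B|$. Each tetrahedron of $B$ has $\deg P+O(|\partial P|)$ copies.

**Definition 4.2.** Let $\operatorname{gr}(B)$ be the infimum of the $a\ge0$ for which there is a $C$ with
$$\|P\|\le a\deg P+C|\partial P|\quad\text{for all patterns }P\text{ over }B.$$

This number does not depend on the triangulation. Given a second triangulation, subdivide $P$ by a common subdivision. Keep the complete lifts of the new tetrahedra, glued along complete faces. Everything lost lies at bounded combinatorial distance from an unglued face. By Lemma 4.1, the new pattern $P'$ satisfies
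$$\|P\|\le\|P'\|+O(|\partial P|),\qquad|\partial P'|=O(|\partial P|),\qquad\deg P'\le\deg P+O(|\partial P|).$$

### 4b. Passing to covers

A pattern $P'$ lying over $P$ is an *$\epsilon$-descendant* of $P$ if, for some $d$,
$$|P'|=d|P|,\qquad|\partial P'|\le d(|\partial P|+\epsilon),\qquad\|P\|\le\|P'\|/d+\epsilon.$$
The patterns $P[\alpha,d]$ with $d$ large are examples. Descendants can be composed, and the errors add. So it suffices to prove the inequality of Definition 4.2 for one $\epsilon$-descendant of $P$, for each $\epsilon>0$.

**Lemma 4.3.** *Let $P$ be a pattern over a cusped manifold $M$, and let $\epsilon>0$.*

*(a) For some $\epsilon$-descendant, the map from the dual complex to $M$ factors up to homotopy through a graph.*

*(b) Suppose a cocycle on the dual complex of $P$, with values in a finite group $H$, lifts to a cocycle with values in a free group. Then it becomes a coboundary on some $\epsilon$-descendant.*

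*Proof.* Part (a) follows from Theorem 3.2, by induction over Definition 3.1.

For (b), we may take the free group on the set $H\setminus\{1\}$. Let $\lambda$ be the total length of the words on the dual edges. Let $g$ be the most frequent letter, and let $\alpha$ be its exponent sum.

On $P[\alpha,d]$ rewrite the words as follows. Erase the letters $g^{\pm1}$, and replace any other letter $h$ read at level $i$ by the letter $g^ihg^{-i}$. The result is again a cocycle with values in the free group. Its image in $H$ differs from the pulled-back cocycle by the gauge transformation equal to $g^i$ on sheet $i$. Its total length is at most $d\lambda(1-1/|H|)$.

Repeat until the length per tetrahedron is as small as we wish. Then unglue the faces that carry non-empty words. $\square$

By the lemma, $P$ has $\epsilon$-descendants which lift to any given finite cover $M_1$ of $M$. Hence
$$\frac{\operatorname{gr}(M)}{\operatorname{Vol}(M)}\le\frac{\operatorname{gr}(M_1)}{\operatorname{Vol}(M_1)}.\tag{9}$$

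### 4c. Comparing two manifolds

**Proposition 4.4.** *If $M$ is cusped and $M_0$ is a closed oriented hyperbolic 3-manifold, then*
$$\frac{\operatorname{gr}(M)}{\operatorname{Vol}(M)}\le\frac{\operatorname{gr}(M_0)}{\operatorname{Vol}(M_0)}.$$

*Proof.* Fix a geodesic triangulation of $M_0=\Gamma_0\backslash\mathbb H^3$. Fix $a>\operatorname{gr}(M_0)$ with its constant from Definition 4.2, and then fix $\eta>0$.

*Step 1: a cover with negligible cusps.* By residual finiteness, $M$ has a finite cover $M_1$ with no closed geodesic shorter than $10$, in which all cusp translations are as long as we wish. Consider the horospherical tori of $M_1$ on which the shortest translation has length $10$. Their total area is an arbitrarily small fraction of $\operatorname{Vol}(M_1)$. Outside the cusps they bound, the injectivity radius exceeds $2$.

Replace each of these cusps by the convex hull of its ideal point and a net of fixed small mesh on its torus. Cut the complement along the Voronoi cells of a similar net, and locally along the planes of the faces of the hull. Triangulate by coning, and cone the boundary triangles to the cusps.

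The compact tetrahedra are geodesic. Their diameters, and the number of them meeting any unit ball, are bounded by universal constants. So for any fixed $R$ we can arrange that at most $\eta\operatorname{Vol}(M_1)$ tetrahedra lie within distance $R$ of a non-compact one. We choose $R$ large in terms of $M_0$.

*Step 2: labels.* Choose a lift to $\mathbb H^3$ of each tetrahedron of $M_1$. The gluings then define a cocycle with values $\gamma\in\pi_1M_1$. Let $\mathcal X=\Gamma_0\backslash PSL_2(\mathbb C)$, which is compact. A *$\delta$-labelling* of a pattern over $M_1$ assigns a point $\xi_t\in\mathcal X$ to each tetrahedron $t$, so that $\xi_t\gamma$ is within $\delta$ of $\xi_{t'}$ across each gluing.

We claim that every pattern has $\epsilon$-descendants with $\delta$-labellings. By Lemma 4.3(a) we may assume that the cocycle lifts to a finitely generated free group $\Phi$ mapping to $\pi_1M_1$.

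Partition $\mathcal X$ into small sets $\mathcal X_i$ of equal Haar measure, and pick a point in each. For each generator $\gamma$ of $\Phi$, the marriage theorem gives a permutation $\sigma$ with $\mathcal X_i\gamma\cap\mathcal X_{\sigma(i)}\neq\emptyset$. So $\Phi$ acts on the finite set of chosen points. If the partition is fine enough, this action is within $\delta$ of the true one for the words occurring in the cocycle. Lemma 4.3(b), applied to this finite action, proves the claim.

*Step 3: an immersion into $M_0$.* Let $P$ be $\delta$-labelled. Call a vertex *complete* if it is finite, its whole star is present, and that star consists of compact tetrahedra. Let $U$ consist of the tetrahedra all of whose vertices are complete.

The label $\xi_t$ maps $t$ locally isometrically into $M_0$. Send each complete vertex to its image under one adjacent label, and extend by straight simplices. There are only finitely many types of stars. So for small $\delta$ the resulting map $U\to M_0$ is a local homeomorphism in the interior, and distorts lengths and volumes by a factor at most $1+\eta$.

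Overlay $U$ with the triangulation of $M_0$ and subdivide barycentrically. Each tetrahedron of $U$ is cut into a number of parts bounded in terms of $M_0$ alone. Let $Q$ be the pattern over $M_0$ formed by the lifts of its tetrahedra to the interior of $U$.

The parts of $P$ outside $Q$, and the unglued faces of $Q$, lie within distance $R$ of a non-compact tetrahedron or of an unglued face of $P$. Put
$$E=C_0\,\eta\operatorname{Vol}(M_1)\deg P+C_1|\partial P|,$$
where $C_0$ does not depend on $M_1$ or $\eta$. For suitable constants, Lemma 4.1 and comparison of volumes give
$$\|P\|\le\|Q\|+E,\qquad|\partial Q|\le E,\qquad\operatorname{Vol}(M_0)\deg Q\le\operatorname{Vol}(M_1)\deg P+E.$$
Hence $\operatorname{gr}(M_1)/\operatorname{Vol}(M_1)\le a/\operatorname{Vol}(M_0)+O(\eta)$. Apply (9) and let $\eta\to0$. $\square$

### 4d. A model manifold

We first need two facts about quantum traces. Let $A$ be the primitive $2r$-th root of unity with $A^2=q$. Let $\Delta$ be a triangulation of a compact oriented surface. The quantum trace [B-W1] maps stated skeins in the complement of the vertices to the balanced Chekhov–Fock algebra of $\Delta$. It is computed by a state sum over triangles and biangles, and it is compatible with flips.

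Assign complex numbers to the vertices, distinct at the two ends of each edge. They define a pleated surface with trivial holonomy and shear parameters $x_e$; on boundary edges we allow any non-zero $x_e$. Let $X_e$ be the square of the generator belonging to $e$. Let $\mathcal Z(\Delta)$ be the quotient of the algebra by the central relations $X_e^r=x_e$.

This is a twisted group algebra of a finite abelian group. We give it the $C^*$-norm $\|\cdot\|_\Delta$ in which monomials are multiples of unitaries.

**Lemma 4.5.** *(a) Suppose the surface is closed. Let $V$ be its $SO(3)$ TQFT space [B-H-M-V], with any even colors at the vertices. Then the eigenvalues of a skein $x$ on $V$ have modulus at most $\|x\|_\Delta$.*

*(b) Suppose the vertex values come from a fixed finite set. A flip whose new edge also has distinct values at its ends changes the norm of any stated skein by a factor at most $N^Ce^{v_3/\pi\delta_N}$.*

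*Proof.* (a) We may treat each component separately. Let it have genus $g$ and $p$ vertices, and put $D=r^{3g-3+p}$. By [F-K-L], the skein algebra has dimension $D^2$ over its center, and its reduced trace takes values in the center. The center is generated by the peripheral loops and the Chebyshev polynomials $T_r(\gamma)$ of simple curves. So $x$ satisfies its reduced characteristic polynomial, which has degree $D$ and central coefficients.

In the TQFT space of the torus, the standard basis satisfies $e_{r-2}=e_0$ and $e_{r-1}=0$. Hence $T_r=e_r-e_{r-2}=-2$. So the center acts on $V$ by a character whose classical shadow is trivial.

Apply the construction of [B-W2] to our pleated surface. It gives a representation of $\mathcal Z(\Delta)$ of dimension $D$ on which the center of the skein algebra acts by the same character. The quantum trace is injective, and all irreducible representations of its target have dimension $D$. So the characteristic polynomial of $x$ in this representation is the specialization of the reduced one. Every eigenvalue on $V$ is therefore an eigenvalue in $\mathcal Z(\Delta)$.

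(b) The coordinate change for a flip of $e$ is a monomial map followed by conjugation by a quantum dilogarithm of $X_e$ (see [F-G]). The hypothesis says that $x_e\ne-1$. On the spectrum of $X_e$ we can therefore solve
$$w(q^2x)=\kappa^{-1}(1+qx)\,w(x),\qquad\kappa^r=1+x_e.$$
On the quotients, the coordinate change is then conjugation by $w(X_e)^{\pm1}$, composed with an isomorphism taking monomials to multiples of monomials. The latter is an isometry. The former has norm at most $\max|w|/\min|w|$, which is bounded by (8). $\square$

**Proposition 4.6.** *For every $\eta>0$ there is a closed oriented hyperbolic $M_0$ with $\operatorname{gr}(M_0)\le(1+\eta)\operatorname{Vol}(M_0)$.*

*Proof.* The figure-eight knot complement has volume $2v_3$. It fibers with once-punctured torus fiber, and its monodromy is realized by two flips. Take a characteristic cover of the fiber, of degree $h$, which factors through the mod 2 homology cover and has large branching order at the puncture.

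Fill in the punctures to obtain a closed surface $\Sigma$ with a triangulation $\Delta$. Let $M_0$ be the mapping torus of the lifted monodromy. It is a degree $h$ cover of a long orbifold filling of the knot complement. By Thurston's Dehn filling theorem [Th], we may assume that $M_0$ is hyperbolic and that $2hv_3\le(1+\eta)\operatorname{Vol}(M_0)$.

The lifted monodromy is realized by $2h$ flips. Every edge that occurs joins distinct vertices, since its image in the torus is non-zero in mod 2 homology. Give the vertices distinct values. We show that $\operatorname{gr}(M_0)\le2hv_3$.

*Reduction to a product.* Triangulate $M_0$ with $(\Sigma,\Delta)$ as a subcomplex. Given $P$, consider $P[\alpha,d]$ with $\alpha$ dual to $\Sigma$. It lies over $\Sigma\times[0,1]$, whose top and bottom triangulations differ by $2hd$ flips. Call its unglued faces away from the top and bottom *defects*. There are at most $d|\partial P|$ of them. Below, $C$ denotes constants independent of $d$, and $C_d$ constants depending on $d$.

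Let $\Sigma'\times[0,1]$ be the union of the complete lifts of the prisms over the triangles of $\Delta$, glued along complete walls. Only a bounded neighborhood of each defect is lost. Subdivide near the defects and apply Lemma 4.1. At a cost $C_d|\partial P|$, we may replace the pattern by a triangulation of $\Sigma'\times[0,1]$. Apart from $C_d|\partial P|$ faces, of finitely many types, its boundary consists of lifts of the top and bottom triangles.

Cone off the boundary circles of $\Sigma'$ to obtain a closed surface $\hat\Sigma$, and give the cone points a new value. The double of $\Sigma'\times[0,1]$ is obtained from $\hat\Sigma\times S^1$ by surgery on the circles through the cone points.

Let $x$ be the colored boundary graph, regarded as a skein missing the vertical lines over the vertices. Our state sum is a combination of polynomially many traces of $x$ on TQFT spaces of $\hat\Sigma$. The coefficients and the dimensions are polynomially bounded. By Lemma 4.5(a), it suffices to bound $\|x\|_\Delta$. This norm may be computed on $\Sigma'$, since the quantum trace of $x$ involves only its interior edges.

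*The norm of $x$.* Push the part of the graph on the side walls down to the bottom, leaving vertical strands in biangles along $\partial\Sigma'$. The state sum formula writes the quantum trace of $x$ as a combination of products $x_1x_0$ of stated top and bottom graphs. The moduli of the coefficients sum to at most $\exp(C_d|\partial P|N)$.

Perform on $\Sigma'$ the lifts of the $2hd$ flips, in order. Skip a flip whenever the two current triangles are not lifts of the required ones. We make at most $2hd\deg P+C_d|\partial P|$ flips. The resulting triangulation $\Delta'$ agrees with the top triangulation outside $C_d|\partial P|$ triangles.

Thus $x_0$ relative to $\Delta$, and $x_1$ relative to $\Delta'$, consist of at most $C\deg P+C_d|\partial P|$ elementary pieces. These are cabled arcs in triangles, and projectors, turns and cable crossings in biangles.

Each piece contributes at most $e^{CN}$ to the sum of the moduli of the terms in the state sum. Indeed, it has $2^{O(r)}$ states. The entries of a Jones–Wenzl projector are powers of $A$ divided by quantum binomial coefficients, up to sign. The entries of a cable crossing have modulus $0$ or $|\{k\}!|\le2^r$.

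Applying Lemma 4.5(b) to $x_1$, we conclude that
$$\|P[\alpha,d]\|\le2hdv_3\deg P+C\deg P+C_d|\partial P|.$$
For this cocycle only $C\deg P+C_d|\partial P|$ weights lie on the cut. So the proof of Lemma 4.1(c) gives
$$\|P\|\le(2hv_3+C/d)\deg P+C_d|\partial P|.$$
Since $d$ is arbitrary, $\operatorname{gr}(M_0)\le2hv_3$. $\square$

## 5. Volume and finite type invariants

*Proof of Theorem 2.* Propositions 4.4 and 4.6 give $\operatorname{gr}(M)\le\operatorname{Vol}(M)$ for each $l\ge1$. Apply Definition 4.2 to an ideal triangulation of $M$ itself, which has degree one and no unglued faces. We obtain
$$\limsup_{N\to\infty}\ \pi\delta_N\log|Z(M;2l+\delta_N)|\le\operatorname{Vol}(M).$$
Proposition 2.8 gives the opposite inequality for the lower limit of the maximum. $\square$

**Corollary 5.1.** *Cusped manifolds with the same $SO(3)$ Turaev–Viro invariants have the same volume. Only finitely many cusped manifolds can have the same such invariants.*

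*Proof.* Apply Theorem 2 with an $l_0$ that is large enough for both manifolds. By the Jørgensen–Thurston theorem [Th], only finitely many hyperbolic 3-manifolds have a given volume. $\square$

*Proof of Theorem 1.* By Proposition 1.1 and Corollary 5.1, hyperbolic links with the same colored Jones polynomials have the same volume, and their complements fall into finitely many homeomorphism types. By [G-L], a knot is determined by its complement up to mirror image and orientation. $\square$

**Remark 5.2.** Mutant knots have the same colored Jones polynomials. So for these polynomials, finite ambiguity cannot be improved to uniqueness. Whether the remaining finite type invariants separate the finitely many knots in Theorem 1 is not settled here.

**Remark 5.3.** The proof gives no explicit value for $l_0$, and does not show that a prescribed $l$ attains the maximum in Theorem 2. Theorem 1 also makes no assertion about satellite knots.
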